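\documentclass[12pt,fleqn]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\bP}{\mathbb P}
\newcommand{\er}{\mathbb R}
\newcommand{\con}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Lipschitz retractions onto $C(K)$-spaces]{Lipschitz retractions onto $C(K)$-spaces:\\ The nonmetrizable case}
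\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lindenstrauss proved in 1964 that $C(K)$ is an absolute Lipschitz retract when the compact space $K$ is metrizable. We show that metrizability cannot be dropped: there is a scattered compactum $K$ of size $\omega_1$ such that $C(K)$ is not even a uniform retract of its bidual. We also prove that the usual axioms of set theory do not decide whether $\ell_\infty/c_0$ is an absolute Lipschitz retract. The answer is positive under the continuum hypothesis and negative in a $ccc$ forcing extension.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ is an \emph{absolute Lipschitz retract} if every metric space containing $X$ admits a Lipschitz retraction onto $X$. Equivalently, every Lipschitz map from a subset of a metric space into $X$ has a Lipschitz extension to the whole space, see \cite[Chapter 1]{BL}. This is the metric counterpart of injectivity, but it is much less restrictive: $c_0$ is an absolute Lipschitz retract, although it is not complemented in $\ell_\infty$.

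By a theorem of Lindenstrauss \cite{Li64}, $C(K)$ is an absolute Lipschitz retract for every metrizable compact space $K$. Kalton \cite{Ka07} showed that in this case the retractions can be taken $2$-Lipschitz. These theorems lead to the following two questions.

\begin{problem}\label{i:1}
Is $C(K)$ an absolute Lipschitz retract for every compact space $K$?
\end{problem}

\begin{problem}\label{i:2}
Is $\ell_\infty/c_0$ an absolute Lipschitz retract?
\end{problem}

The space $C(K)^{\ast\ast}$ is injective, so $C(K)$ is an absolute Lipschitz retract exactly when it is a Lipschitz retract of its bidual. Thus \ref{i:1} and \ref{i:2} are instances of the problem, going back to \cite{Li64}, of whether every Banach space is a Lipschitz retract of its bidual. Kalton \cite{Ka11} proved that the quotient map $\ell_\infty\lra\ell_\infty/c_0$ has no uniformly continuous selection on the unit ball, and used this to build a nonseparable counterexample to the general problem; see \cite{So26} for a recent discussion. To our knowledge, neither his example nor later work answers the two questions above. The linear version of \ref{i:2} has long been settled: $\ell_\infty/c_0$ is separably injective but not injective, see Amir \cite{Am64}, Avil\'es and Todorcevic \cite{AT11} and the monograph \cite{SIBS}.

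We solve both problems. The main results are as follows.

\begin{description}
\item[Theorem \ref{sc:1}] There is a scattered compact space $K$ of cardinality $\omega_1$ such that no uniformly continuous map from the unit ball of $C(K)^{\ast\ast}$ into $C(K)$ fixes the unit ball of $C(K)$. Hence Problem \ref{i:1} has a negative answer in ZFC, at the least possible weight, and even for an Asplund space whose bidual is $\ell_\infty(\omega_1)$.

\item[Theorem \ref{ch:1}] Every Lipschitz map into $\ell_\infty/c_0$ whose domain has density $\le\omega_1$ has a Lipschitz extension to every larger metric space. In particular, under the continuum hypothesis (CH) $\ell_\infty/c_0$ is an absolute Lipschitz retract.

\item[Theorem \ref{gen:1}] In a $ccc$ forcing extension, $\ell_\infty/c_0$ is not a uniform retract of its bidual. Together with the previous result, this shows that Problem \ref{i:2} is independent of ZFC.
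\end{description}

Our counterexamples have a parallel in the work of Avil\'es, Marciszewski and Plebanek \cite{AMP} on twisted sums of $c_0$ and $C(K)$. They turn a lifting problem into a question on continuous maps from $\omega^\ast$ to a compact set of functionals, that is, on countable discrete extensions of that set. They then defeat any given constant by a finite system of sets that cannot be separated in a suitable extension.

We deal with nonlinear maps. In Theorem \ref{r:2} the dual ball corresponds to a compact space of almost increasing functions on an ordinal. The inseparable systems correspond to long chains of such functions whose consecutive members cannot be told apart. For $\ell_\infty/c_0$ the obstruction is again a countable discrete extension, this time a generic one. To locate the chains we use Kalton's interlaced sets \cite{Ka07b,Ka11} and a pressing down argument of the kind applied to $C[0,\omega_1]$ by Pelant, Holick\'y and Kalenda \cite{PHK}. Other borrowed devices are credited where they appear.

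All our counterexamples are nonseparable, and they say nothing about the separable case of the bidual problem. We also leave open the exact strength of a positive answer to \ref{i:2}.

\begin{problem}\label{i:3}
Can $\ell_\infty/c_0$ be an absolute Lipschitz retract when CH fails? What happens under Martin's axiom and $\omega_1<\con$?
\end{problem}

\section{Preliminaries}\label{prel}

Banach spaces are real and compact spaces are Hausdorff. We write $B_X$ for the closed unit ball of $X$. `Almost all $n$' means all but finitely many $n\in\omega$. For stationary sets, Fodor's lemma and forcing we refer to Kunen \cite{Ku}.

\subsection{Retractions}
We regard $C(K)$ as a subspace of $\ell_\infty(K)$, the space of all bounded functions on $K$. Say that $C(K)$ \emph{admits a uniform retraction} if there is a uniformly continuous map $R:B_{\ell_\infty(K)}\lra C(K)$ with $Rf=f$ for every $f\in B_{C(K)}$. This certainly holds if $C(K)$ is an absolute Lipschitz retract.

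\begin{lemma}\label{prel:1}
If some uniformly continuous map $R_0:B_{C(K)^{\ast\ast}}\lra C(K)$ is the identity on $B_{C(K)}$, then $C(K)$ admits a uniform retraction.
\end{lemma}

\begin{proof}
The space $C(K)^{\ast\ast}$ is $1$-injective, see \cite[Chapter 1]{SIBS}. Hence the canonical embedding of $C(K)$ extends to an operator $T:\ell_\infty(K)\lra C(K)^{\ast\ast}$ of norm one. Put $R=R_0\circ T$.
\end{proof}

\subsection{The space $\ell_\infty/c_0$ and countable discrete extensions}\label{prel:cde}
We identify $\ell_\infty/c_0$ with $C(\omega^\ast)$, where $\omega^\ast$ is the space of nonprincipal ultrafilters on $\omega$. It is a Banach lattice of density $\con$. Real numbers stand for constant functions, so $\|u\|\le\delta$ means that $-\delta\le u\le\delta$.

Let $X$ be a closed subset of a compact space $Z$, and let $(z_n)$ be a sequence in $Z$ whose cluster points all lie in $X$. Then
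\[ (X\times\{\omega\})\cup\{(z_n,n):n\in\omega\}\sub Z\times[0,\omega]\]
is a \emph{countable discrete extension} of $X$ in the terminology of \cite{AMP}: a compact space obtained by adding countably many isolated points to $X$. It gives the continuous map
\[ \vf:\omega^\ast\lra X,\qquad \vf(\cU)=\lim_{n\to\cU}z_n.\]

\subsection{Interlaced sets}\label{prel:int}
Let $\kappa$ be an infinite cardinal. The $k$-element subsets of $\kappa$ are identified with increasing sequences, and $[\kappa]^k$ denotes the family of all of them. We say that $x=(\alpha_1,\ldots,\alpha_k)$ and $y=(\beta_1,\ldots,\beta_k)$ are \emph{interlaced} if
\[\alpha_1<\beta_1<\alpha_2<\beta_2<\cdots<\alpha_k<\beta_k.\]
In this case we put $\alpha_{k+1}=\kappa$ and
\[ I(x,y)=\bigcup_{i=1}^k[\alpha_i,\beta_i),\qquad J(x,y)=\bigcup_{i=1}^k[\beta_i,\alpha_{i+1}).\]
These two sets partition $[\alpha_1,\kappa)$; the first contains $x$ and the second contains $y$.

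\section{Retractions and almost increasing functions}\label{r}

For $m\ge1$ let $V_m=\{0,1/m,2/m,\ldots,1\}$ and
\[ X_m(\kappa)=\big\{c\in V_m^{\kappa}: c(\alpha)\le c(\beta)+1/m \mbox{ whenever } \alpha<\beta<\kappa\big\}.\]
This is a closed subset of the compact space $V_m^\kappa$. Given a continuous map $\vf:K\lra X_m(\kappa)$ and $x=(\alpha_1,\ldots,\alpha_k)\in[\kappa]^k$, define $f_x\in B_{C(K)}$ by
\begin{equation}\label{r:fx}
 f_x(z)=\frac1k\sum_{i=1}^k\vf(z)(\alpha_i).
\end{equation}

\begin{definition}\label{r:1}
A continuous map $\vf:K\lra X_m(\kappa)$ is \emph{$k$-smoothable} if there are functions $g_x\in C(K)$, for $x\in[\kappa]^k$, such that
\begin{enumerate}[(S1)]
\item $\|g_x-f_x\|<1/4$ for every $x$;
\item $\|g_x-g_y\|<1/(8m)$ whenever $x$ and $y$ are interlaced.
\end{enumerate}
\end{definition}

The next theorem does for retractions what the bounded criterion \cite[Theorem 3.2]{AMP} does for twisted sums.

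\begin{theorem}\label{r:2}
If $C(K)$ admits a uniform retraction, then there are $m,k\ge1$ such that, for every $\kappa$, every continuous map $\vf:K\lra X_m(\kappa)$ is $k$-smoothable.
\end{theorem}

\begin{proof}
Let $R$ be a uniform retraction and let
\[ w(t)=\sup\{\|Ru-Rv\|: u,v\in B_{\ell_\infty(K)},\ \|u-v\|\le t\}.\]
Choose $m$ with $w(1/m)<1/4$, and then $k$ with $w(1/k)<1/(8m)$. Given $\vf$, put
\[ u_\alpha(z)=\max_{\xi\le\alpha}\vf(z)(\xi)\qquad\mbox{for } \alpha<\kappa,\ z\in K.\]
The functions $u_\alpha:K\lra[0,1]$ need not be continuous, but they are nondecreasing in $\alpha$. By the definition of $X_m(\kappa)$,
\[ \vf(z)(\alpha)\le u_\alpha(z)\le\vf(z)(\alpha)+1/m.\]
For $x=(\alpha_1,\ldots,\alpha_k)$ let $u_x=\frac1k\sum_i u_{\alpha_i}$ and $g_x=Ru_x$. We have $\|u_x-f_x\|\le1/m$ and $Rf_x=f_x$, which gives (S1). If $x$ and $y=(\beta_1,\ldots,\beta_k)$ are interlaced, then monotonicity yields
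\[ 0\le u_y-u_x=\frac1k\sum_{i=1}^k(u_{\beta_i}-u_{\alpha_i})\le\frac1k(u_{\beta_k}-u_{\alpha_1})\le\frac1k,\]
and (S2) follows.
\end{proof}

We shall refute smoothability with the help of two lemmas. The first describes the forbidden finite configuration. Write
\[\Lambda_m=\big\{(a,b)\in\{0,1,\ldots,m\}^2:|a-b|\le1\big\}.\]

\begin{lemma}\label{r:3}
Let $\eta=1/(8m)$. There are no functions $G,H:\Lambda_m\lra\er$ satisfying the following for all pairs from $\Lambda_m$:
\begin{enumerate}[(a)]
\item $|G(a,b)-a/m|<1/4$;
\item $|G(a,b)-H(a,b)|\le\eta$;
\item $|G(a,b)-G(a,b')|\le\eta$ and $|H(a,b)-H(a',b)|\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (b) and (c), for every $j<m$ the consecutive terms of
\[ G(j,j),\quad G(j,j+1),\quad H(j,j+1),\quad H(j+1,j+1),\quad G(j+1,j+1)\]
differ by at most $\eta$. Hence $G(m,m)-G(0,0)\le4m\eta=1/2$. But (a) gives $G(m,m)>3/4$ and $G(0,0)<1/4$.
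\end{proof}

The second lemma will produce interlaced $x,y$ for which $g_x$ and $g_y$ depend on different coordinates above $\min x$.

\begin{lemma}\label{r:4}
Let $\theta$ be an infinite regular cardinal, $\kappa=\theta^+$ and $k\ge1$. Suppose that to every $x\in[\kappa]^k$ there is assigned a set $S(x)\sub\kappa$ with $|S(x)|<\theta$. Then there are interlaced $x,y\in[\kappa]^k$ such that
\[ S(x)\cap J(x,y)=\emptyset\quad\mbox{and}\quad S(y)\cap I(x,y)=\emptyset.\]
\end{lemma}

\begin{proof}
The set $E=\{\alpha<\kappa:{\rm cf}(\alpha)=\theta\}$ is stationary. By a \emph{$k$-tree} we mean a nonempty family $T$ of increasing sequences from $E$ of length $\le k$ which is closed under initial segments, and in which every sequence of length $<k$ has $\kappa$ many one-term extensions.
\medskip

\noindent{\sc Claim.} Let $b_1,\ldots,b_k$ be ordinal-valued functions on $[E]^k$ such that $b_i(x)<\alpha_i$ for every $x=(\alpha_1,\ldots,\alpha_k)$ and $i\le k$. Then there is a $k$-tree $T$ such that, for $x\in T\cap[E]^k$, the value $b_i(x)$ depends only on $(\alpha_1,\ldots,\alpha_{i-1})$.
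\medskip

We use induction on $k$; for $k=0$ take $T=\{\emptyset\}$. Let $k\ge1$ and $t\in[E]^{k-1}$. Each of the functions $\alpha\mapsto b_i(t^\frown\alpha)$ is regressive on the part of $E$ lying above $t$. Applying Fodor's lemma $k$ times, we get a stationary set $E_t\sub E$, lying above $t$, on which all of them are constant. Denote the constants by $b'_i(t)$. The inductive hypothesis, applied to $b'_1,\ldots,b'_{k-1}$, gives a $(k-1)$-tree $T'$. Then
\[ T=T'\cup\{t^\frown\alpha:t\in T'\cap[E]^{k-1},\ \alpha\in E_t\}\]
satisfies {\sc Claim}.
\medskip

Now let $x=(\alpha_1,\ldots,\alpha_k)\in[E]^k$. Since $|S(x)|<\theta={\rm cf}(\alpha_i)$, there are $b_i(x)<\alpha_i$ with $S(x)\cap\alpha_i\sub b_i(x)$. Choose also $b_{k+1}(x)<\kappa$ with $S(x)\sub b_{k+1}(x)$. Take $T$ as in {\sc Claim}. For $t\in T$ of length $i\le k$, let $b(t)$ be the common value of $b_{i+1}(x)$ over all $x\in T\cap[E]^k$ extending $t$.

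Choose successively $\alpha_1<\beta_1<\alpha_2<\cdots<\beta_k$ so that, for every $i$, the sequences $(\alpha_1,\ldots,\alpha_i)$ and $(\beta_1,\ldots,\beta_i)$ lie in $T$ and
\[ \alpha_i>b(\beta_1,\ldots,\beta_{i-1}),\qquad \beta_i>b(\alpha_1,\ldots,\alpha_i).\]
Let $x=(\alpha_1,\ldots,\alpha_k)$ and $y=(\beta_1,\ldots,\beta_k)$. Every element of $S(x)$ below $\alpha_{i+1}$ is smaller than $b(\alpha_1,\ldots,\alpha_i)$, so $S(x)$ misses $[\beta_i,\alpha_{i+1})$. Every element of $S(y)$ below $\beta_i$ is smaller than $b(\beta_1,\ldots,\beta_{i-1})$, so $S(y)$ misses $[\alpha_i,\beta_i)$.
\end{proof}

\section{A scattered compactum of size $\omega_1$}\label{sc}

We can now answer Problem \ref{i:1}. Recall that the class of scattered compacta is closed under finite products, closed subspaces and continuous images, see \cite[Section 8.5]{Se71}.

\begin{theorem}\label{sc:1}
There is a scattered compact space $K$ of cardinality and weight $\omega_1$ such that $C(K)$ admits no uniform retraction. Consequently, $C(K)$ is not an absolute Lipschitz retract, and no uniformly continuous map $B_{C(K)^{\ast\ast}}\lra C(K)$ is the identity on $B_{C(K)}$.
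\end{theorem}

\begin{proof}
For $m,k\ge1$ define $\pi:[0,\omega_1]^{2k}\times V_m^{2k+1}\lra V_m^{\omega_1}$ by
\[ \pi(\gamma_1,\ldots,\gamma_{2k},v_0,\ldots,v_{2k})(\alpha)=v_j,\quad\mbox{where } j=|\{i:\gamma_i\le\alpha\}|.\]
This map is continuous because the intervals $[0,\alpha]$ are clopen. Its image consists of the step functions $\omega_1\lra V_m$ having at most $2k+1$ intervals of constancy. Let $K_{m,k}$ be the intersection of this image with $X_m(\omega_1)$.

Each $K_{m,k}$ is a scattered compact space of cardinality at most $\omega_1$. It contains the characteristic function of every interval $[\alpha,\omega_1)$, so its cardinality and weight equal $\omega_1$. Let $K$ be the one-point compactification of the topological sum of all the spaces $K_{m,k}$. Then $K$ is also scattered, of cardinality and weight $\omega_1$.

Suppose that $C(K)$ admits a uniform retraction, and take $m,k$ from Theorem \ref{r:2}. The summand $K_{m,k}$ is clopen in $K$. Hence the map $\vf:K\lra X_m(\omega_1)$ which is the inclusion on $K_{m,k}$ and sends all other points to $0$ is continuous. Let $g_x$, for $x\in[\omega_1]^k$, witness that $\vf$ is $k$-smoothable, and put $\eta=1/(8m)$.

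The function $g_x$ is uniformly continuous on the compact set $K_{m,k}\sub V_m^{\omega_1}$. So there is a finite set $S(x)\sub\omega_1$ such that
\begin{equation}\label{sc:supp}
 |g_x(c)-g_x(c')|\le\eta\quad\mbox{whenever } c,c'\in K_{m,k}\mbox{ agree on } S(x).
\end{equation}
Apply Lemma \ref{r:4} with $\theta=\omega$ to get interlaced $x,y$, and write $I=I(x,y)$ and $J=J(x,y)$. For $(a,b)\in\Lambda_m$ let
\[ c_{a,b}=\frac am\,\chi_I+\frac bm\,\chi_J.\]
This function vanishes below $\min x$, and then alternates on $2k$ intervals between two values that differ by at most $1/m$. Thus $c_{a,b}\in K_{m,k}$. Put
\[ G(a,b)=g_x(c_{a,b}),\qquad H(a,b)=g_y(c_{a,b}).\]

We check the three conditions of Lemma \ref{r:3}. As $x\sub I$, we have $f_x(c_{a,b})=a/m$, so (a) follows from (S1). Condition (b) follows from (S2). The functions $c_{a,b}$ and $c_{a,b'}$ agree outside $J$, hence on $S(x)$. Likewise, $c_{a,b}$ and $c_{a',b}$ agree on $S(y)$. Therefore (c) follows from (\ref{sc:supp}), and we have reached a contradiction.

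The remaining assertions follow from the definition of a uniform retraction and Lemma \ref{prel:1}.
\end{proof}

\section{The space $\ell_\infty/c_0$ under the continuum hypothesis}\label{ch}

Theorem \ref{sc:1} shows that Lipschitz maps into $C(K)$ may fail to extend even when their domain has density $\omega_1$. We prove here, in ZFC, that this never happens for $K=\omega^\ast$.

\begin{theorem}\label{ch:1}
Let $A$ be a nonempty subset of a metric space $(M,d)$, and suppose that the density of $A$ is at most $\omega_1$. Then every $1$-Lipschitz map $f:A\lra\ell_\infty/c_0$ has a $91$-Lipschitz extension $\wt f:M\lra\ell_\infty/c_0$.
\end{theorem}

We first extend $f$ from countable pieces of $A$, using McShane's formula \cite{Mc34} over finite sets that grow slowly with the coordinate $n$. We do not try to make these partial extensions agree. Instead, we index them by two ordinals and make them monotone in each index, which is enough to glue them by averaging. The construction starts from a standard family of finite sets.

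\begin{lemma}\label{ch:2}
There are finite sets $D_h(\beta)\sub\beta+1$, for $\beta<\omega_1$ and $h\in\omega$, such that $\beta\in D_h(\beta)\sub D_{h+1}(\beta)$ and, whenever $\alpha<\beta$, we have $D_h(\alpha)\sub D_h(\beta)$ for almost all $h$.
\end{lemma}

\begin{proof}
Put $D_h(0)=\{0\}$. For $\beta>0$ write $\beta=\{\beta_j:j\in\omega\}$, allowing repetitions, and let $D_h(\beta)=\{\beta\}\cup\bigcup_{j\le h}D_h(\beta_j)$.
\end{proof}

\begin{proposition}\label{ch:3}
Let $f$ be as in Theorem \ref{ch:1}, and let $a_\gamma\in A$ for $\gamma<\omega_1$. There are $1$-Lipschitz maps $\Phi_{\alpha,\beta}:M\lra\ell_\infty/c_0$, for $\alpha\le\beta<\omega_1$, such that for every $x\in M$
\begin{enumerate}[(i)]
\item $\|\Phi_{\alpha,\beta}(x)-f(a_\gamma)\|\le d(x,a_\gamma)$ whenever $\gamma\le\alpha\le\beta$;
\item $\Phi_{\alpha,\beta}(x)\le\Phi_{\alpha',\beta'}(x)$ whenever $\alpha'\le\alpha\le\beta\le\beta'$.
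\end{enumerate}
\end{proposition}

\begin{proof}
For every $\gamma$ fix a bounded sequence $(f_n(\gamma))_n$ representing $f(a_\gamma)$. Call $h\in\omega$ \emph{good for} $(\beta,n)$ if
\[ |f_n(\xi)-f_n(\zeta)|\le d(a_\xi,a_\zeta)+\frac1{h+1}\quad\mbox{for all }\xi,\zeta\in D_h(\beta).\]
Since $f$ is $1$-Lipschitz and $D_h(\beta)$ is finite, a fixed $h$ is good for $(\beta,n)$ for almost all $n$. Let $h_\beta(n)$ be the largest $h\le n$ that is good for $(\beta,n)$, and put $h_\beta(n)=0$ if there is none. Then $h_\beta(n)\to\infty$, and $h_\beta(n)$ is good for $(\beta,n)$ for almost all $n$.
\medskip

\noindent{\sc Claim.} If $\beta\le\beta'$ then $h_{\beta'}(n)\le h_\beta(n)$ for almost all $n$.
\medskip

Indeed, for almost all $n$ the number $h=h_{\beta'}(n)$ is good for $(\beta',n)$ and is so large that $D_h(\beta)\sub D_h(\beta')$. Then $h\le n$ is good for $(\beta,n)$ too.
\medskip

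For $\alpha\le\beta$, $x\in M$ and $n\in\omega$ put
\[ \Phi^n_{\alpha,\beta}(x)=\min\big\{f_n(\xi)+d(x,a_\xi):\xi\in D_{h_\beta(n)}(\alpha)\big\}.\]
Each $\Phi^n_{\alpha,\beta}$ is a $1$-Lipschitz function of $x$.

Fix $\gamma\le\alpha$. For almost all $n$, the number $h=h_\beta(n)$ is good for $(\beta,n)$ and $\gamma\in D_h(\alpha)\sub D_h(\beta)$. For such $n$ we have $\Phi^n_{\alpha,\beta}(x)\le f_n(\gamma)+d(x,a_\gamma)$, while for every $\xi\in D_h(\alpha)$
\begin{align*}
 f_n(\xi)+d(x,a_\xi)&\ge f_n(\gamma)-d(a_\gamma,a_\xi)+d(x,a_\xi)-\frac1{h+1}\\
 &\ge f_n(\gamma)-d(x,a_\gamma)-\frac1{h+1}.
\end{align*}
It follows that
\[ \limsup_n|\Phi^n_{\alpha,\beta}(x)-f_n(\gamma)|\le d(x,a_\gamma).\]
In particular, the sequence $(\Phi^n_{\alpha,\beta}(x))_n$ is bounded. Let $\Phi_{\alpha,\beta}(x)$ be its class in $\ell_\infty/c_0$. Then $\Phi_{\alpha,\beta}$ is $1$-Lipschitz and satisfies (i).

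If $\alpha'\le\alpha\le\beta\le\beta'$, then by Lemma \ref{ch:2} and {\sc Claim}
\[ D_{h_{\beta'}(n)}(\alpha')\sub D_{h_{\beta'}(n)}(\alpha)\sub D_{h_\beta(n)}(\alpha)\]
for almost all $n$. A minimum over a smaller set can only be larger, so (ii) holds.
\end{proof}

To glue these maps, we assign to a point of $M$ the first point of $A$ within a given radius, and average over the radius. This device is familiar from Calinescu, Karloff and Rabani \cite{CKR} and Lee and Naor \cite{LN}. Here the order is a well-ordering, and two radii are used at once.

\begin{proof}[Proof of Theorem \ref{ch:1}]
Extending $f$ by continuity, we may assume that $A$ is closed. Let $\{a_\gamma:\gamma<\omega_1\}$ be dense in $A$, repetitions being allowed, and take $\Phi_{\alpha,\beta}$ from Proposition \ref{ch:3}. Write $r(x)={\rm dist}(x,A)$. For $t>r(x)$ let
\[ \iota(x,t)=\min\{\gamma:d(x,a_\gamma)<t\}.\]
This ordinal is a nonincreasing function of $t$, and the triangle inequality gives
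\begin{equation}\label{ch:shift}
 \iota(y,t+d(x,y))\le\iota(x,t)\quad\mbox{for all } x,y\in M\mbox{ and } t>r(x).
\end{equation}

For $x\in M\sm A$ and $1<s\le t$ define
\[ \psi_x(s,t)=\Phi_{\iota(x,\,t\,r(x)),\ \iota(x,\,s\,r(x))}(x).\]
If $\tau>1$ and $a=a_{\iota(x,\tau r(x))}$, then \ref{ch:3}(i) shows that
\begin{equation}\label{ch:near}
 \|\psi_x(s,t)-f(a)\|\le d(x,a)<\tau\, r(x)\quad\mbox{whenever } 1<s\le t\le\tau.
\end{equation}
On $[6/5,5]$ the function $t\mapsto\iota(x,t\,r(x))$ is bounded by a countable ordinal, and its level sets are intervals. So on the rectangle $P=[6/5,3]\times[3,5]$ the function $\psi_x$ is bounded, Borel and countably valued, hence Bochner integrable. With $Q=[2,3]\times[3,4]$, put
\[ \wt f(x)=\iint_Q\psi_x(s,t)\;{\rm d}s\,{\rm d}t\quad\mbox{for } x\notin A,\qquad \wt f(x)=f(x)\quad\mbox{for } x\in A.\]
Fix distinct $x,y\in M$ and write $\delta=d(x,y)$.
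\medskip

\noindent{\sc Claim 1.} If $\min(r(x),r(y))\ge5\delta$ then $\|\wt f(x)-\wt f(y)\|\le91\delta$.
\medskip

Let $r=r(x)$ and $\eps=\delta/r\le1/5$. As $|r(y)-r|\le\delta$, for $(s,t)\in Q$ we have
\[ t\,r(y)+\delta\le(t+5\eps)r,\qquad s\,r(y)-\delta\ge(s-4\eps)r\ge 6r/5.\]
Hence (\ref{ch:shift}) yields
\[ \iota(x,(t+5\eps)r)\le\iota(y,t\,r(y))\le\iota(y,s\,r(y))\le\iota(x,(s-4\eps)r).\]
Using first that the maps $\Phi_{\alpha,\beta}$ are $1$-Lipschitz, and then \ref{ch:3}(ii), we get
\[ \psi_y(s,t)\le\psi_x(s-4\eps,t+5\eps)+\delta.\]
The positive cone of $\ell_\infty/c_0$ is closed, so this inequality can be integrated over $Q$. Thus
\[ \wt f(y)\le\iint_{Q'}\psi_x+\delta,\quad\mbox{where } Q'=Q+(-4\eps,5\eps)\sub P.\]
The sets $Q\sm Q'$ and $Q'\sm Q$ have the same area, which is at most $9\eps$. By (\ref{ch:near}) with $\tau=5$, all values of $\psi_x$ on $P$ lie within $5r$ of a single vector. Therefore
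\[ \Big\|\iint_{Q'}\psi_x-\iint_Q\psi_x\Big\|\le2\cdot9\eps\cdot5r=90\delta,\]
and so $\wt f(y)\le\wt f(x)+91\delta$. Exchanging $x$ and $y$ completes the proof of {\sc Claim 1}.
\medskip

\noindent{\sc Claim 2.} If $\min(r(x),r(y))<5\delta$ then $\|\wt f(x)-\wt f(y)\|\le89\delta$.
\medskip

For every $z\in M$ there is $a(z)\in A$ such that
\[ d(z,a(z))\le4r(z)\quad\mbox{and}\quad\|\wt f(z)-f(a(z))\|\le4r(z).\]
For $z\in A$ take $a(z)=z$, and otherwise use (\ref{ch:near}) with $\tau=4$. Our assumption gives $r(x)+r(y)<11\delta$, so
\begin{align*}
 \|\wt f(x)-\wt f(y)\|&\le4r(x)+4r(y)+d(a(x),a(y))\\
 &\le8r(x)+8r(y)+\delta\le89\delta.
\end{align*}
The two claims together prove the theorem.
\end{proof}

\begin{corollary}[CH]\label{ch:4}
The space $\ell_\infty/c_0$ is a $91$-Lipschitz retract of every metric space that contains it, in particular of its bidual.
\end{corollary}

\begin{proof}
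Under CH the density of $\ell_\infty/c_0$ is $\omega_1$, so Theorem \ref{ch:1} applies to the identity map of this space.
\end{proof}

\section{A generic countable discrete extension}\label{gen}

The functions $g_x$ of Section \ref{sc} depend, up to a small error, on finitely many coordinates. In a $ccc$ extension, a real depends on countably many coordinates of the generic object. This will allow us to repeat the argument one cardinal higher and obtain the following.

\begin{theorem}\label{gen:1}
There is a $ccc$ poset forcing that $\ell_\infty/c_0$ admits no uniform retraction. In the extension, $\ell_\infty/c_0$ is not an absolute Lipschitz retract, and no uniformly continuous map from the unit ball of its bidual into $\ell_\infty/c_0$ fixes the unit ball of $\ell_\infty/c_0$.
\end{theorem}

We use a variant of Hechler's poset \cite{He74} for embedding a partial order into $\omega^\omega$. A condition in $\bP$ is a triple $p=(F_p,\ell_p,s_p)$, where $F_p\sub\omega_2$ is finite, $\ell_p\in\omega$ and $s_p:F_p\times\ell_p\lra\omega$. We declare $q\le p$ if $F_p\sub F_q$, $\ell_p\le\ell_q$, $s_p\sub s_q$ and
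\begin{equation}\label{gen:ord}
 s_q(\alpha,n)\le s_q(\beta,n)+1\quad\mbox{for }\alpha<\beta\mbox{ in } F_p\mbox{ and }\ell_p\le n<\ell_q.
\end{equation}
This relation is transitive. Two conditions with the same $\ell$ whose functions agree on their common domain have their union as a common extension. By the $\Delta$-system lemma, $\bP$ is therefore $ccc$ and preserves cardinals.

Any condition can be extended so that $F_p$ contains a given ordinal and $\ell_p$ exceeds a given number: fill the new entries with zeros. Hence a generic filter yields functions $d_\alpha\in\omega^\omega$, for $\alpha<\omega_2$. By (\ref{gen:ord}), if $\alpha<\beta$ then $d_\alpha(n)\le d_\beta(n)+1$ for almost all $n$.

In the extension, for $m\ge1$ define $z^m_n\in V_m^{\omega_2}$ by
\[ z^m_n(\alpha)=\min(d_\alpha(n),m)/m.\]
All cluster points of the sequence $(z^m_n)_n$ lie in $X_m(\omega_2)$. As in \ref{prel:cde}, we obtain a countable discrete extension of $X_m(\omega_2)$ and a continuous map $\vf_m:\omega^\ast\lra X_m(\omega_2)$. For $x=(\alpha_1,\ldots,\alpha_k)$, the function $f_x$ given by (\ref{r:fx}) is the class in $\ell_\infty/c_0$ of the sequence
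\[ f_x(n)=\frac1k\sum_{i=1}^k\frac{\min(d_{\alpha_i}(n),m)}m.\]

\begin{proposition}\label{gen:2}
The poset $\bP$ forces that, for all $m,k\ge1$, the map $\vf_m$ is not $k$-smoothable.
\end{proposition}

\begin{proof}
Suppose otherwise. Every element of $\ell_\infty/c_0$ is represented by a sequence of rationals. So there are a condition $p_0$, numbers $m,k$ and names $\dot g_x$, for $x\in[\omega_2]^k$, such that $p_0$ forces the following, with $\eta=1/(8m)$. Each $\dot g_x$ is a sequence of rationals, and for all interlaced $x,y$ the inequalities
\begin{equation}\label{gen:ineq}
 |\dot g_x(n)-\dot f_x(n)|<1/4,\qquad|\dot g_x(n)-\dot g_y(n)|<\eta
\end{equation}
hold for almost all $n$.

We work in the ground model. For every $x$ and $n$ choose an antichain $\cA_{x,n}$, maximal below $p_0$, of conditions deciding $\dot g_x(n)$. By $ccc$, the set
\[ S(x)=\bigcup\{F_e:e\in\cA_{x,n},\ n\in\omega\}\]
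is countable. Lemma \ref{r:4} with $\theta=\omega_1$ gives interlaced $x,y$ such that $S(x)\cap J=\emptyset$ and $S(y)\cap I=\emptyset$, where $I=I(x,y)$ and $J=J(x,y)$.

Take $p\le p_0$ such that $x\cup y\sub F_p$ and $p$ forces (\ref{gen:ineq}), for this pair $x,y$, at all $n\ge\ell_p$. From now on $n=\ell_p$. Let
\[ W=\{q\le p:\ell_q>n\}.\]
For $q\in W$ and $(a,b)\in\Lambda_m$, let $q[a,b]$ be the condition obtained from $q$ by replacing, for each $\xi\in F_p$, the entry $s_q(\xi,n)$ with $a\chi_I(\xi)+b\chi_J(\xi)$. The new entries vanish below $\min x$ and lie in $\{a,b\}$ from $\min x$ on. Since $|a-b|\le1$, they satisfy (\ref{gen:ord}) relative to $p$. Hence $q[a,b]\in W$.
\medskip

\noindent{\sc Claim 1.} There is $q\in W$ such that, for every $(a,b)\in\Lambda_m$, the condition $q[a,b]$ extends a member of $\cA_{x,n}$ and a member of $\cA_{y,n}$.
\medskip

If $q\in W$, then requirement (\ref{gen:ord}) for extensions of $q$ concerns only coordinates larger than $n$. This has two consequences. First, $q'\le q$ implies $q'[a,b]\le q[a,b]$. Second, every $u\le q[a,b]$ equals $q'[a,b]$ for some $q'\le q$: to get $q'$, restore in $u$ the entries of $q$ on $F_p\times\{n\}$. By the second fact we can extend $q$ so as to take care of one pair $(a,b)$, and by the first this is not undone by further extensions. As $\Lambda_m$ is finite, {\sc Claim 1} follows.
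\medskip

Fix such $q$. Let $G(a,b)$ and $H(a,b)$ be the values of $\dot g_x(n)$ and $\dot g_y(n)$ forced by $q[a,b]$.
\medskip

\noindent{\sc Claim 2.} $G(a,b)=G(a,b')$ and $H(a,b)=H(a',b)$ for all pairs from $\Lambda_m$.
\medskip

Take $e\in\cA_{x,n}$ with $q[a,b]\le e$. The set $F_e\sub S(x)$ misses $J$, so $q[a,b]$ and $q[a,b']$ have the same entries on $F_e\times\ell_q$. They also have the same $F$ and the same $\ell$. Whether a condition extends $e$ depends only on these data. Hence $q[a,b']\le e$, and the two conditions force the same value of $\dot g_x(n)$. The second equality is proved in the same way, using $S(y)\cap I=\emptyset$.
\medskip

Finally, $x\sub I\cap F_p$, so $q[a,b]$ forces $\dot f_x(n)=a/m$. As $q[a,b]\le p$, (\ref{gen:ineq}) gives
\[ |G(a,b)-a/m|<1/4,\qquad|G(a,b)-H(a,b)|<\eta.\]
Together with {\sc Claim 2}, this contradicts Lemma \ref{r:3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen:1}]
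Force with $\bP$. By Proposition \ref{gen:2} and Theorem \ref{r:2}, the space $C(\omega^\ast)=\ell_\infty/c_0$ admits no uniform retraction in the extension. The assertion on the bidual follows from Lemma \ref{prel:1}.
\end{proof}

Corollary \ref{ch:4} and Theorem \ref{gen:1} give the answer to Problem \ref{i:2}.

\begin{corollary}\label{gen:3}
If ZFC is consistent, then it neither proves nor refutes that $\ell_\infty/c_0$ is an absolute Lipschitz retract. The same holds for the existence of a Lipschitz, or uniformly continuous, retraction of $(\ell_\infty/c_0)^{\ast\ast}$ onto $\ell_\infty/c_0$.
\end{corollary}

\begin{remark}\label{gen:4}
The proof of Theorem \ref{r:2} uses the equality $Rf=f$ only for the functions $f_x$. In the extension by $\bP$, let $A$ be the set of these functions for all the maps $\vf_m$ and all $k$. Then $|A|\le\omega_2$, and the inclusion of $A$ in $\ell_\infty/c_0$ has no uniformly continuous extension to $B_{\ell_\infty(\omega^\ast)}$. Thus the bound $\omega_1$ in Theorem \ref{ch:1} cannot be raised to $\omega_2$ in ZFC, whatever constant is allowed.
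\end{remark}

\end{document}
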